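\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\p}{\partial}
\newcommand{\lesa}{\lesssim}
\newcommand{\D}{\mathcal{D}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\Xt}{\widetilde{X}}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Relativistic membranes with non-localised data]{Global well-posedness for two dimensional relativistic membranes with non-localised data}
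\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global well-posedness and scattering for the timelike minimal surface equation on $\RR^{1+2}$, in any codimension, when the initial space-time gradient is small in $H^s(\RR^2)$ with $s>2$. This is the range of the classical local theory, and no weights, symmetry or angular regularity are assumed. As a consequence, small irrotational $H^s$ perturbations of a two dimensional Chaplygin gas at rest exist for all time. The proof writes the equation as a Dirac equation and uses a Fierz identity to rearrange its null forms, following the treatment of the cubic Dirac equation by Bournaveas and Candy. The null frame spaces used there are replaced by norms built from causal curves and time functions, which survive quasilinear perturbations.
\end{abstract}

\maketitle
\tableofcontents

%----------------------------------------------------------------
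\section{Introduction}
%----------------------------------------------------------------

Let $q\ge1$. The graph of a map $\phi:\RR^{1+n}\to\RR^q$ with small gradient is a timelike minimal submanifold of Minkowski space when
\begin{equation}\label{eq:membrane}
\begin{split}
\p_\alpha\big(\sqrt{|\det \mathbf g|}\,\mathbf g^{\alpha\beta}\p_\beta\phi\big)&=0,\\
(\phi,\p_t\phi)(0)&=(\phi_0,\phi_1).
\end{split}
\end{equation}
Here $\mathbf g_{\alpha\beta}=\eta_{\alpha\beta}-\p_\alpha\phi\cdot\p_\beta\phi$ is the induced metric, $\mathbf g^{\alpha\beta}$ is its inverse, and $\eta=\mathrm{diag}(1,-1,\dots,-1)$. Our subject is the case $n=2$, which describes a relativistic membrane. We write $d\phi=(\p_t\phi,\nabla\phi)$ and always measure regularity in terms of $d\phi$.

The scaling $\phi\mapsto\lambda^{-1}\phi(\lambda t,\lambda x)$ singles out the space $d\phi\in\dot H^{n/2}$. The energy method gives local well-posedness in $H^s$ for $s>\frac n2+1$ \cite{Kato,Majda}, and Ai-Ifrim-Tataru \cite{AIT} lowered this to $s>\frac{11}8$ when $n=2$. Global existence for small \emph{localised} data is due to Brendle \cite{Brendle} and Lindblad \cite{Lindblad}, and to Allen-Andersson-Isenberg \cite{AAI} in higher codimension. For general two dimensional equations with the null condition, see Alinhac \cite{Alinhac} for compactly supported data, and Cai-Lei-Masmoudi \cite{CLM} and Hou-Yin \cite{HY} for data in weighted spaces. These global results all use commuting vector fields to obtain pointwise decay.

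Much less is known if the data is only small in a Sobolev space. Stefanov \cite{Stefanov} proved global existence for $n\ge4$, and for radial data when $n=3$, by means of the $L^2_tL^\infty_x$ Strichartz estimate. For non-radial data in three dimensions, the recent results on quasilinear wave equations of Gao-Li-Yin \cite{GLY} and Zhang-Zhou \cite{ZZ} need, respectively, a weight $\langle x\rangle^\mu$ and angular derivatives. When $n=2$, Wang-Zhou \cite{WZ} obtained global solutions for small \emph{radial} data in the critical space. Without symmetry the best Strichartz norm in the plane is $L^4_tL^\infty_x$, and for data of size $\epsilon$ the standard argument stops at time $\epsilon^{-4}$. To our knowledge it has been an open problem whether small Sobolev data, of any regularity, leads to a global membrane. We show that it does.

\begin{theorem}\label{thm:main}
Let $n=2$, $q\ge1$ and $s>2$. There is $\epsilon>0$ with the following property. If
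$$\|(\phi_1,\nabla\phi_0)\|_{H^s(\RR^2)}<\epsilon,$$
then \eqref{eq:membrane} has a unique global solution with $d\phi\in C(\RR,H^s)$, and
$$\sup_{t\in\RR}\|d\phi(t)\|_{H^s}\lesa\|d\phi(0)\|_{H^s}.$$
Higher regularity persists, and on compact time intervals $d\phi$ is a continuous function of the data. Moreover, there are solutions $\phi_\pm$ of $\Box\phi_\pm=0$ such that
$$\lim_{t\to\pm\infty}\|d\phi(t)-d\phi_\pm(t)\|_{H^s}=0.$$
\end{theorem}

Theorem \ref{thm:main} has a consequence for the compressible Euler equations with the Chaplygin pressure $-\varrho^{-1}$,
\begin{equation}\label{eq:euler}
\p_\tau\varrho+\nabla\cdot(\varrho\bv)=0,\qquad \p_\tau\bv+\bv\cdot\nabla\bv=\tfrac12\nabla\varrho^{-2}.
\end{equation}
This system is totally linearly degenerate. Majda \cite{Majda} conjectured that for such systems, data in $H^s$ with $s>\frac n2+1$ typically gives a global smooth solution, unless the solution itself leaves every compact set of admissible states. For small irrotational flows this is known under localisation assumptions. See \cite{Alinhac,HY} for $n=2$, and Gao-Yin \cite{GY} for $n=3$ with a weight $\langle x\rangle^{1+\mu}$. We remove these assumptions in the plane.

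\begin{theorem}\label{thm:gas}
Let $s>2$. There is $\epsilon>0$ such that if $\|(\varrho_0-1,\bv_0)\|_{H^s(\RR^2)}<\epsilon$ and $\operatorname{curl}\bv_0=0$, then \eqref{eq:euler} has a global solution with this data, $(\varrho-1,\bv)\in C(\RR,H^s)$, and
$$\sup_{\tau\in\RR}\|(\varrho-1,\bv)(\tau)\|_{W^{1,\infty}}\lesa\|(\varrho_0-1,\bv_0)\|_{H^s}.$$
\end{theorem}

\begin{remark}
After rescaling, global existence and scattering in Theorem \ref{thm:main} hold whenever the scale invariant quantity $\|d\phi(0)\|_{L^2}^{1-1/s}\|d\phi(0)\|_{\dot H^s}^{1/s}$ is small.
\end{remark}

\begin{remark}
Ifrim and Tataru have conjectured that cubic dispersive flows in two or more dimensions have global scattering solutions for small non-localised data. See \cite{IPT} for a recent proof in the case of water waves. Waves in the plane decay only like $t^{-1/2}$, as for a one dimensional dispersive flow, and so the cubic order of \eqref{eq:membrane} is of little help on its own.
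\end{remark}

\begin{remark}
We do not reach the regularity of the local result \cite{AIT}. Theorem \ref{thm:gas} says nothing about Majda's conjecture for large data or for flows with vorticity.
\end{remark}

Our starting point is the work of Bournaveas-Candy \cite{BC} on the massless cubic Dirac equation, where the $L^2_tL^\infty_x$ estimate is also missing. They keep the vector valued operator $\p_t+\sigma\cdot\nabla$ instead of diagonalising it, and use a Fierz identity to expose the null structure. They then build the spinor projections $\Pi_\omega$ into the null frame spaces of Tataru \cite{Tataru}, after which the bilinear null form estimate is a version of H\"older's inequality. We apply this scheme to $d\phi$, viewed as a spinor. Lorentz invariance forces every term in the energy identity to contain two null forms, and the Fierz identity lets us choose which factors are paired with each other.

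The null frame spaces themselves are tied to the flat light cone, from which the high frequencies of a membrane drift away. We therefore use two more flexible norms. The energy in null frames is replaced by the flux through \emph{all} spacelike or null surfaces. This is controlled by an energy identity with no loss of derivatives. The $L^2L^\infty$ norm in null frames is replaced by an $L^2$ norm along \emph{all} causal curves, weighted by the spinor projection attached to the velocity of the curve. The two are linked by the value function of a control problem, which acts like the ghost weight of Alinhac \cite{Alinhac}. A naive estimate for the second norm loses one derivative. We halve this loss by cutting space-time into frequency dependent layers, in the spirit of the short time intervals of Bahouri-Chemin \cite{BaCh}, and this gives the range $s>2$.

The pairing of travelling waves with a flux bound also appears in Klainerman-Rodnianski \cite{KR}. Estimates along timelike curves for three dimensional waves were proved by Chen \cite{Chen}. Theorem \ref{thm:gas} uses the correspondence between membranes and the Chaplygin gas found by Bordemann-Hoppe \cite{BH}.

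Subsection \ref{subsec:structure} contains the spinor formulation and a model estimate for free waves. Sections \ref{sec:notation} and \ref{sec:spaces} fix the notation and the norms. We state two linear estimates in Section \ref{sec:linear}, and prove the bilinear and multilinear estimates in Sections \ref{sec:bilinear} and \ref{sec:multi}. Both main theorems are deduced in Section \ref{sec:gwp}. The proofs of the linear estimates occupy Sections \ref{sec:curves} and \ref{sec:energy}.

\subsection{Structure of the membrane equation}\label{subsec:structure}

From now on $n=2$, and Greek indices are raised with $\eta$. For covectors $z=(z_0,z')$ and $\tilde z$ in $\RR^{1+2}$ let $Q(z,\tilde z)=z_0\tilde z_0-z'\cdot\tilde z'$. For $q$-tuples of covectors we put $Q(w,z)=\sum_IQ(w^I,z^I)$, and we let $\bQ(w)$ be the symmetric matrix with entries $Q(w^I,w^{I'})$. We consider Lagrangians
\begin{equation}\label{eq:L}
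L(w)=\tfrac12Q(w,w)+F(\bQ(w)),
\end{equation}
where $F$ is real analytic near $0$ with $F(0)=0$ and $F'(0)=0$. We assume that for small $w$
\begin{equation}\label{eq:causal}
L''(w)[c\otimes\ell,c\otimes\ell]\ge0\qquad\text{whenever } c\in\RR^q,\ Q(\ell,\ell)=0.
\end{equation}
This says that disturbances travel no faster than light.

Since $\det\mathbf g=\det(\id-\bQ(d\phi))$, the equation \eqref{eq:membrane} comes from $L=1-\sqrt{\det(\id-\bQ)}$, which has the form \eqref{eq:L}. To check \eqref{eq:causal}, let $K=\id-\bQ(w)$, $b^I=Q(w^I,\ell)$, $\tilde b=K^{-1/2}b$ and $\tilde c=K^{-1/2}c$. Then $\bQ(w+\theta c\otimes\ell)=\bQ(w)+\theta(bc^T+cb^T)$, and so
$$\det\big(\id-\bQ(w+\theta c\otimes\ell)\big)=\det K\,\big((1-\theta\,\tilde b\cdot\tilde c)^2-\theta^2|\tilde b|^2|\tilde c|^2\big).$$
Hence the left side of \eqref{eq:causal} equals $\sqrt{\det K}\,|\tilde b|^2|\tilde c|^2\ge0$.

Define $G$ by $L'(w)[z]=Q(w+G(w),z)$. The Euler-Lagrange equation of \eqref{eq:L} is
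\begin{equation}\label{eq:EL}
\Box\phi+\p^\alpha G_\alpha(d\phi)=0,\qquad \Box=\p_t^2-\Delta.
\end{equation}
Thus Theorem \ref{thm:main} is a special case of the next result.

\begin{theorem}\label{thm:general}
Let $s>2$ and let $L$ satisfy \eqref{eq:L} and \eqref{eq:causal}. Then the statement of Theorem \ref{thm:main} holds for the equation \eqref{eq:EL}.
\end{theorem}

Expanding $F$ gives $G(w)=\sum_m\G_m(w,\dots,w)$, where $m\ge3$ is odd and $\G_m$ is symmetric and $m$-linear. Each of the $q$ covectors making up $\G_m(z_1,\dots,z_m)$ is a linear combination of the monomials
\begin{equation}\label{eq:monomial}
Q(z_1^{I_1},z_2^{I_2})\cdots Q(z_{m-2}^{I_{m-2}},z_{m-1}^{I_{m-1}})\,z_m^{I_m}
\end{equation}
and of those obtained by permuting $z_1,\dots,z_m$. By analyticity, the absolute values of the coefficients sum to at most $C^m$.

We next introduce spinors. Let
$$\sigma^1=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad \sigma^2=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad \D=\p_t+\sigma\cdot\nabla .$$
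By a \emph{spinor} we mean a real matrix with two rows. We write $\langle u,v\rangle=\tr(u^Tv)$ and $|u|^2=\langle u,u\rangle$, and define the current and the null form
$$\bj(u)=\big(\langle u,\sigma^1u\rangle,\langle u,\sigma^2u\rangle\big),\qquad u\wedge v=u^TJv.$$
The entries of $u\wedge v$ are the determinants formed from a column of $u$ and a column of $v$. The column $(\cos\theta,\sin\theta)^T$ has current $(\cos2\theta,\sin2\theta)$. Summing over columns, we get
\begin{equation}\label{eq:current}
|\bj(u)|\le|u|^2,\qquad 2|u\wedge v|^2=|u|^2|v|^2-\bj(u)\cdot\bj(v).
\end{equation}
For vectors in $\RR^2$ the Fierz identity takes the form $(a\wedge b)u+(b\wedge u)a+(u\wedge a)b=0$. Take its wedge product with $v$ and then the $\ell^2$ norm over all choices of columns. This gives, for arbitrary spinors,
\begin{equation}\label{eq:fierz}
|a\wedge b|\,|u\wedge v|\le|u\wedge a|\,|b\wedge v|+|u\wedge b|\,|a\wedge v|.
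\end{equation}

To a covector $z$ we attach the symmetric spinor $[z]=z_0\id-\sigma\cdot z'$. For a $q$-tuple, $[w]$ consists of the blocks $[w^I]$ placed side by side, and the identities below are understood block by block. We omit the brackets in wedge products and in function space norms. Polarising $\det[z]=Q(z,z)$ gives
\begin{equation}\label{eq:Qwedge}
|Q(z,\tilde z)|\lesa|z\wedge\tilde z|.
\end{equation}

Now let $\phi$ solve \eqref{eq:EL}, and write $w=d\phi$ and $G=G(w)$. Then $\D[w]=(\Box\phi)\id=-(\p^\alpha G_\alpha)\id$, and transposing gives
\begin{equation}\label{eq:dt}
\p_t[w]=-\p_j[w]\sigma^j-(\p^\alpha G_\alpha)\id.
\end{equation}
Every $2\times2$ matrix $K$ satisfies $(\tr K)\id=K-JK^TJ$. We apply this to $K=\D[G]$, whose trace is $2\p^\alpha G_\alpha$, and arrive at the Dirac equation
\begin{equation}\label{eq:dirac}
\D\big[w+\tfrac12G\big]=JH,\qquad H=\tfrac12\big(\p_t[G]+\p_j[G]\sigma^j\big)J.
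\end{equation}
In $H$, and in the first term on the right of \eqref{eq:dt}, the constant matrices act from the right. They only mix columns, and so they preserve the null structure.

We end with the estimate for free waves which motivates our norms. Call a curve $t\mapsto\gamma(t)\in\RR^2$ \emph{causal} if it is $1$-Lipschitz. For $\omega\in\sph^1$ put
$$B_\gamma(t)=\big(\id-\sigma\cdot\dot\gamma(t)\big)^{1/2},\qquad \Pi_\omega=\tfrac12(\id+\sigma\cdot\omega),\qquad p_\omega(t)=t-\omega\cdot\gamma(t).$$
As $\Pi_\omega\sigma^j\Pi_\omega=\omega_j\Pi_\omega$, the operator norm of $B_\gamma\Pi_\omega$ is given by
\begin{equation}\label{eq:BPi}
\|B_\gamma(t)\Pi_\omega\|^2=1-\omega\cdot\dot\gamma(t)=\dot p_\omega(t).
\end{equation}
Let $\U(t)=e^{-t\sigma\cdot\nabla}$ be the free propagator.

\begin{lemma}\label{lem:free}
If $f$ is a Schwartz spinor, $u=\U(t)f$ and $\gamma$ is causal, then
$$\|B_\gamma(t)u(t,\gamma(t))\|_{L^2_t(\RR)}\lesa\|f\|_{\dot H^{1/2}}.$$
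\end{lemma}

\begin{proof}
As in \cite[Section 1.1]{BC}, polar coordinates express $u$ as a superposition of travelling waves,
\begin{equation}\label{eq:plane}
u(t,x)=\int_{\sph^1}\Pi_\omega f_\omega(t-\omega\cdot x)\,d\omega,\qquad f_\omega(p)=\frac1{4\pi^2}\int_\RR e^{-irp}\widehat f(r\omega)|r|\,dr.
\end{equation}
By \eqref{eq:BPi}, the weight $B_\gamma$ supplies exactly the Jacobian of $t\mapsto p_\omega(t)$. The left side is therefore at most $\int\|f_\omega\|_{L^2}d\omega$, and we conclude by the Cauchy-Schwarz inequality and Plancherel's theorem.
\end{proof}

%----------------------------------------------------------------
\section{Notation}\label{sec:notation}
%----------------------------------------------------------------

We work on a slab $S_T=[0,T]\times\RR^2$. Constants may depend on $s$, $q$ and $L$, but never on $T$. A field on $S_T$ is \emph{regular} if all of its derivatives, including the field itself, lie in $C([0,T],L^2)$. Spatial translates are denoted by $u^y(t,x)=u(t,x-y)$. The gradient $\nabla u$ of a spinor is regarded as a spinor with twice as many columns.

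The letters $\lambda,\nu$ range over $\{1,2,4,\dots\}$. We use a standard Littlewood-Paley decomposition $1=\sum_\lambda P_\lambda$, in which the symbol of $P_1$ is supported in $\{|\xi|\le2\}$, and that of $P_\lambda$ in $\{\lambda/2\le|\xi|\le2\lambda\}$ for $\lambda>1$. The kernel of $P_\lambda$ is $\psi_\lambda$, and $u_\lambda=P_\lambda u$. For sequences we put $\|b\|_{\ell^2_s}^2=\sum_\lambda\lambda^{2s}|b_\lambda|^2$.

\subsection{The local theory}\label{subsec:local}

We use the following classical facts, for which see \cite{Kato}, \cite[Chapter 2]{Majda} and \cite[Chapter 16]{Taylor}. Consider a symmetric hyperbolic system $A^\alpha(U)\p_\alpha U=0$ on $\RR^{1+2}$, with smooth coefficients and $A^0>0$ for $|U|\le\delta_0$. Let $s>2$ and $U(0)\in H^s$ with $\|U(0)\|_{L^\infty}<\delta_0$. Then there is a unique maximal solution in $C_tH^s\cap C^1_tH^{s-1}$, and on compact subintervals of its lifespan it depends continuously on the data. As long as $\sup|U|<\delta_0$ and $\nabla U$ stays bounded, the solution can be continued, retains any higher Sobolev regularity, and satisfies
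\begin{equation}\label{eq:classical}
\|U(t)\|_{H^s}\lesa\|U(0)\|_{H^s}\exp\big(C|t|\,\|\nabla U\|_{L^\infty_{t,x}}\big).
\end{equation}
Smooth solutions have finite speed of propagation, and are determined in the domain of dependence of a spacelike surface by their values on that surface.

These facts apply to \eqref{eq:euler} with $U=(\varrho-1,\bv)$, after multiplying the two equations by $\varrho^{-3}$ and $\varrho$. They also apply to \eqref{eq:EL} with $U=w=d\phi$. Indeed \eqref{eq:EL} has the form $A^{\alpha\beta}(w)\p_\alpha\p_\beta\phi=0$, with symmetric matrices $A^{\alpha\beta}=A^{\beta\alpha}$ close to $\eta^{\alpha\beta}\id$. It is therefore equivalent to
$$A^{00}\p_tw_0+2A^{0j}\p_jw_0+A^{ij}\p_iw_j=0,\qquad -A^{ij}(\p_tw_j-\p_jw_0)=0.$$

%----------------------------------------------------------------
\section{Function spaces}\label{sec:spaces}
%----------------------------------------------------------------

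We need substitutes for $L^\infty_tL^2_x$, $L^2_tL^\infty_x$ and $L^1_tL^2_x$. They correspond to the spaces $[NF^\pm]^*$, $PW^\pm$ and $NF^\pm$ of \cite{BC}, but involve no decomposition into caps.

\subsection{The flux norms $X$ and $\Xt$}

A \emph{time function} is a Lipschitz function $W:S_T\to[0,1]$ with $\p_tW\ge|\nabla W|$ almost everywhere. It is \emph{slow} if also $\p_tW\le1$. The matrix $\D W=\p_tW\,\id+\sigma\cdot\nabla W$ is then non-negative, and we define the pointwise semi-norm
$$|u|_W^2=\langle u,(\D W)u\rangle=|u|^2\p_tW+\bj(u)\cdot\nabla W\le2|u|^2\p_tW.$$
This expression is linear in $W$, and we also use it for positive multiples of time functions. Taking the supremum over all time functions, we set
$$\|u\|_X=\sup_W\big\||u|_W\big\|_{L^2(S_T)},\qquad \|u\|_{\Xt}=\inf_{u=u'+u''}\big(\|u'\|_X+\|u''\|_{L^2(S_T)}\big).$$
If $u\in H^1(S_T)$ then $\p_t|u|^2+\nabla\cdot\bj(u)=2\langle u,\D u\rangle$. Multiplying by $W$ and integrating by parts gives
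\begin{equation}\label{eq:flux}
\|u\|_X^2\le\|u(T)\|_{L^2_x}^2+2\|\langle u,\D u\rangle\|_{L^1(S_T)}.
\end{equation}

\subsection{The curve norms $\Gamma$ and $Y$}

For a bounded continuous spinor field $a$ we define
$$\|a\|_\Gamma=\sup_{\gamma\text{ causal}}\|B_\gamma(t)a(t,\gamma(t))\|_{L^2([0,T])},$$
and
$$\|a\|_Y=\|a\|_\Gamma+\|a\|_{L^\infty(S_T)},\qquad \|a\|_{Y^1}=\|a\|_Y+\|\nabla a\|_Y.$$

\subsection{The spaces $N$ and $Z$}

Source terms in the energy inequality are measured by
$$\|H\|_N=\|H\|_{L^2(S_T)}+\sup_{\|u\|_X\le1}\|H\wedge u\|_{L^1(S_T)}.$$
We also need a stronger norm. Let $\|H\|_Z$ be the infimum of $\|g\|_{L^2(S_T)}$ over all $g\ge0$ for which there is a slow time function $W$ such that, almost everywhere in $S_T$,
\begin{equation}\label{eq:Z}
|H\wedge v|\le g\,|v|_W\qquad\text{for every spinor } v.
\end{equation}

\begin{lemma}\label{lem:basic}
\leavevmode
\begin{enumerate}
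\item[(i)] We have
$$\|u\|_{L^\infty_tL^2_x}\le\|u\|_X\lesa\|u\|_{L^2_xL^\infty_t},\qquad \|a\|_\Gamma\lesa\|a\|_{L^2_tL^\infty_x},\qquad \|H\|_N\lesa\|H\|_Z.$$
If $W$ is slow, then $\||u|_W\|_{L^2}\lesa\|u\|_{\Xt}$.
\item[(ii)] All of the above norms are countably subadditive and invariant under spatial translations. Right multiplication by a constant matrix is bounded in each of them, and spatial convolution with a scalar kernel $k$ has norm at most $\|k\|_{L^1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{(i):} For the first bound, let $W=W(t)$ rise linearly from $0$ to $1$ on a short interval. The others follow from $|u|_W^2\le2|u|^2\p_tW$, $\int_0^T\p_tW\,dt\le1$ and $\|B_\gamma\|\le\sqrt2$. To control $\|H\|_{L^2}$ we take $v=\id$ in \eqref{eq:Z}.

\textbf{(ii):} The norms $X,\Gamma,Y,N$ are built from suprema of Lebesgue norms of linear expressions. They satisfy Minkowski's integral inequality, and the claims follow for them and for $\Xt$ and $Y^1$. For $Z$, only sums and convolutions need comment. Suppose $H_i$ satisfies \eqref{eq:Z} with $(W_i,g_i)$, and let $\theta_i=\|g_i\|_{L^2}/\sum_l\|g_l\|_{L^2}$. By Cauchy-Schwarz, $\sum_iH_i$ satisfies \eqref{eq:Z} with $W=\sum_i\theta_iW_i$ and $g^2=\sum_i\theta_i^{-1}g_i^2$, and $\|g\|_{L^2}=\sum_i\|g_i\|_{L^2}$. In the same way, if $\|k\|_{L^1}=1$ then $k*H$ satisfies \eqref{eq:Z} with $|k|*W$ and $(|k|*g^2)^{1/2}$.
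\end{proof}

%----------------------------------------------------------------
\section{Linear Estimates}\label{sec:linear}
%----------------------------------------------------------------

The first estimate shows that the curve norm costs one derivative, the same as the $L^\infty$ norm in Bernstein's inequality.

\begin{theorem}[Bound along causal curves]\label{thm:curve}
Let $\lambda\ge1$ and let $u$ be a regular spinor field with spatial Fourier support in $\{|\xi|\le2\lambda\}$. If $\D u=JH$, then
$$\|u\|_\Gamma\lesa\lambda^{1/2}\|u(0)\|_{L^2_x}+\lambda\|u\|_{\Xt}+\|H\|_Z.$$
\end{theorem}

The proof is in Section \ref{sec:curves}. The second estimate concerns the linearisation of \eqref{eq:EL}, and is the only place where \eqref{eq:causal} enters.

\begin{theorem}[Energy inequality]\label{thm:energy}
Let $w,z,R$ be regular $q$-tuples of covector fields, with $\|w\|_{L^\infty}$ sufficiently small. Assume that
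$$\p_\alpha z_\beta=\p_\beta z_\alpha,\qquad \p^\alpha\big(z+G'(w)z+R\big)_\alpha=0,$$
and put
\begin{equation}\label{eq:r}
r=\|R\|_N+\|\p_tR\|_N+\big\|\p_t\big(G'(w)\big)z\big\|_N.
\end{equation}
\begin{enumerate}
\item[(i)] We have $\|z\|_X\lesa\|z(0)\|_{L^2_x}+\|R(0)\|_{L^2_x}+r$.
\item[(ii)] If $W$ is a slow time function with $W(0,\cdot)=0$ and $W(T,\cdot)=1$, then
$$\|z(0)\|_{L^2_x}^2\lesa\int_{S_T}|z|^2\p_tW+r\big(r+\|z\|_X\big).$$
\end{enumerate}
\end{theorem}

The proof is in Section \ref{sec:energy}. Part (ii) is needed only for Theorem \ref{thm:gas}.

%----------------------------------------------------------------
\section{Bilinear Estimates}\label{sec:bilinear}
%----------------------------------------------------------------

The next lemma turns a bound along causal curves into a time function. The construction is the dynamic programming principle of optimal control.

\begin{lemma}\label{lem:value}
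Let $a$ be a regular spinor field. There is a Lipschitz function $W_a$ on $S_T$ with
$$0\le W_a\le\|a\|_\Gamma^2,\qquad |\nabla W_a|\le\p_tW_a\le2\|a\|_{Y^1}^2,$$
such that almost everywhere $2|u\wedge a|^2\le|u|_{W_a}^2$ for every spinor $u$.
\end{lemma}

\begin{proof}
Define
$$W_a(t,x)=\sup\Big\{\int_0^t|B_\gamma(t')a(t',\gamma(t'))|^2\,dt'\ :\ \gamma\text{ causal},\ \gamma(t)=x\Big\}.$$
Then $0\le W_a\le\|a\|_\Gamma^2$. Translates of causal curves are causal, so
$$\big|W_a(t,x-y)^{1/2}-W_a(t,x)^{1/2}\big|\le\|a^y-a\|_\Gamma\le|y|\,\|\nabla a\|_\Gamma.$$
Hence $W_a$ is Lipschitz in $x$ with constant $2\|a\|_\Gamma\|\nabla a\|_\Gamma$. Splitting a curve at time $t$, we find for $h>0$ that
$$W_a(t+h,x)\le\sup_{|y|\le h}W_a(t,x+y)+2h\|a\|_{L^\infty}^2\le W_a(t,x)+2h\|a\|_{Y^1}^2.$$
In the other direction, prolong a curve by a segment with velocity $e\in\RR^2$, $|e|\le1$. This gives
$$W_a(t+h,x+he)\ge W_a(t,x)+\int_0^h\big(|a|^2-e\cdot\bj(a)\big)(t+t',x+t'e)\,dt'.$$
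Thus $W_a$ is Lipschitz, and at each point of differentiability
$$\p_tW_a+e\cdot\nabla W_a\ge|a|^2-e\cdot\bj(a)\ge0\qquad\text{for all }|e|\le1.$$
In particular $\p_tW_a\ge|\nabla W_a|$. Given $u\ne0$, we take $e=\bj(u)/|u|^2$, multiply by $|u|^2$, and apply \eqref{eq:current}.
\end{proof}

\begin{corollary}[$L^2$ bilinear estimate]\label{cor:bilinear}
If $a$ is regular, then $\|u\wedge a\|_{L^2(S_T)}\le\|u\|_{\Xt}\|a\|_Y$.
\end{corollary}

\begin{proof}
The function $W_a$ is $\|a\|_\Gamma^2$ times a time function, so $\|u'\wedge a\|_{L^2}\le\|u'\|_X\|a\|_\Gamma$. We also have $\|u''\wedge a\|_{L^2}\le\|u''\|_{L^2}\|a\|_{L^\infty}$.
\end{proof}

%----------------------------------------------------------------
\section{Multilinear Estimates}\label{sec:multi}
%----------------------------------------------------------------

Because of the Fierz identity, the rough factor in \eqref{eq:monomial} may sit in any position.

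\begin{theorem}\label{thm:multi}
For regular $z_1,\dots,z_m$ we have
\begin{align}
\|\G_m(z_1,\dots,z_m)\|_N&\le C^m\|z_1\|_{\Xt}\prod_{l\ge2}\|z_l\|_Y,\label{eq:multiN}\\
\|\G_m(z_1,\dots,z_m)\|_Z&\le C^m\|z_1\|_{\Xt}\prod_{l\ge2}\|z_l\|_{Y^1}.\label{eq:multiZ}
\end{align}
\end{theorem}

\begin{proof}
We claim that for every spinor $v$
\begin{equation}\label{eq:pointwise}
|\G_m(z_1,\dots,z_m)\wedge v|\le C^m\sum_{\substack{i,j\ge2\\ i\ne j}}|z_1\wedge z_i|\,|z_j\wedge v|\prod_{l\notin\{1,i,j\}}|z_l|.
\end{equation}
It suffices to consider one monomial. If $z_1$ occurs inside a factor $Q$, let $z_i$ be its partner and $z_j$ the uncontracted covector, and use \eqref{eq:Qwedge}. If $z_1$ is the uncontracted covector, then the monomial contains a factor $Q$ pairing some $z_i$ and $z_j$, because $m\ge3$. By \eqref{eq:Qwedge} we are left with $|z_i\wedge z_j|\,|z_1\wedge v|$, and we apply \eqref{eq:fierz}. This proves the claim.

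Taking $v=\id$ in \eqref{eq:pointwise} and using Corollary \ref{cor:bilinear} once bounds the $L^2$ part of the $N$ norm. Taking $v$ to be a field with $\|v\|_X\le1$ and using the corollary twice bounds the other part. This gives \eqref{eq:multiN}.

For \eqref{eq:multiZ}, normalise $\|z_l\|_{Y^1}=1$ for $l\ge2$. By Lemma \ref{lem:value}, $W=\frac1{2m}\sum_{l\ge2}W_{z_l}$ is a slow time function, and $|z_j\wedge v|\le m^{1/2}|v|_W$ for $j\ge2$. Hence \eqref{eq:Z} holds with $g=C^m\sum_{i\ge2}|z_1\wedge z_i|$, and Corollary \ref{cor:bilinear} bounds $\|g\|_{L^2}$.
\end{proof}

We now sum over frequencies. Given a regular $w$, define
$$A=\|w\|_{Y^1}+\|\p_tw\|_Y,\qquad b_\lambda=\|w_\lambda\|_X+\lambda^{-1}\|\p_tw_\lambda\|_{\Xt},\qquad M=\|b\|_{\ell^2_s}.$$
These are finite by Lemma \ref{lem:basic}(i). We also set
$$n_\lambda=\|P_\lambda G(w)\|_Z+\lambda^{-1}\|\p_tP_\lambda G(w)\|_Z,\qquad R^{(\lambda)}=P_\lambda G(w)-G'(w)w_\lambda,$$
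and let $r_\lambda$ be the quantity \eqref{eq:r} with $z=w_\lambda$ and $R=R^{(\lambda)}$.

\begin{corollary}\label{cor:nonlinear}
Let $s>2$. If $A$ is sufficiently small, then $\|n\|_{\ell^2_s}+\|r\|_{\ell^2_s}\lesa A^2M$.
\end{corollary}

\begin{proof}
Fix $\lambda$ and $m$. Let $w^{lo}=\sum_{\nu\le\lambda/(8m)}w_\nu$, where the sum may be empty, and let $w^{hi}=w-w^{lo}$. With
$$c_{\lambda,m}=\sum_{\nu>\lambda/(8m)}\Big(1+\frac\nu\lambda\Big)b_\nu$$
we have
\begin{gather*}
\|w^{hi}\|_{\Xt}\le c_{\lambda,m},\qquad \|\p_tw^{hi}\|_{\Xt}\le\lambda c_{\lambda,m},\\
\|w^{lo}\|_{Y^1}+\|\p_tw^{lo}\|_Y+\lambda^{-1}\|\p_tw^{lo}\|_{Y^1}\lesa A.
\end{gather*}
Since $s>1$, Young's inequality gives $\|c_{\cdot,m}\|_{\ell^2_s}\lesa m^sM$. It is therefore enough to show that $\G_m$ contributes at most
$$\kappa=C^mA^{m-1}c_{\lambda,m}$$
to $n_\lambda$ and $r_\lambda$. Powers of $m$ are absorbed into $C^m$.

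\textbf{Step 1: the bound for $n_\lambda$.} The operator $P_\lambda$ annihilates any product of at most $m$ low frequency factors. Telescoping, we write $P_\lambda\G_m(w,\dots,w)$ as a sum of $m$ terms in which one entry is $w^{hi}$ and the others are $w$ or $w^{lo}$. By \eqref{eq:multiZ}, its $Z$ norm is at most $\kappa$. Its time derivative is $m$ times
$$P_\lambda\G_m(\p_tw^{hi},w,\dots,w)+P_\lambda\G_m(\p_tw^{lo},w,\dots,w).$$
The first term has $Z$ norm at most $\lambda\kappa$ by \eqref{eq:multiZ}. In the second we telescope again and put $w^{hi}$ in $\Xt$. This bounds its $Z$ norm by $\lambda\kappa$. Using \eqref{eq:multiN} instead, we also get
\begin{equation}\label{eq:lowN}
\|P_\lambda\G_m(\p_tw^{lo},w,\dots,w)\|_N\le\kappa.
\end{equation}

\textbf{Step 2: the bound for $r_\lambda$.} By \eqref{eq:multiN}, both $\G_m(w_\lambda,w,\dots,w)$ and $\G_m(w_\lambda,\p_tw,w,\dots,w)$ have $N$ norm at most $\kappa$. Together with Step 1, this takes care of $R^{(\lambda)}$ and $\p_t(G'(w))w_\lambda$. Since
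$$\p_tR^{(\lambda)}=\big[P_\lambda,G'(w)\big]\p_tw-\p_t\big(G'(w)\big)w_\lambda,$$
only the commutator remains. As $P_\lambda w^{lo}=0$, the contribution of $\p_tw^{lo}$ is covered by \eqref{eq:lowN}. With $\zeta=\p_tw^{hi}$, the rest is $m$ times
$$\int_{\RR^2}\psi_\lambda(y)\Big(\G_m(\zeta^y,w^y,\dots,w^y)-\G_m(\zeta^y,w,\dots,w)\Big)dy.$$
We telescope the difference and apply \eqref{eq:multiN} with $\zeta^y$ in $\Xt$. Since $\|w^y-w\|_Y\le|y|A$ and $\int|y||\psi_\lambda(y)|\,dy\lesa\lambda^{-1}$, the $N$ norm is again at most $\kappa$.
\end{proof}

%----------------------------------------------------------------
\section{Proof of Global Well-posedness}\label{sec:gwp}
%----------------------------------------------------------------

We first prove a bound for regular solutions which is uniform in $T$.

\begin{theorem}\label{thm:apriori}
Let $s>2$, and let $\phi$ solve \eqref{eq:EL} with $w=d\phi$ regular on $S_T$. If $\E=\|w(0)\|_{H^s}$ is sufficiently small, independently of $T$, then
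$$A+M\lesa\E,\qquad \|n\|_{\ell^2_s}+\|r\|_{\ell^2_s}\lesa\E^3.$$
\end{theorem}

\begin{proof}
Lengthening the slab by $h$ increases $\|a\|_\Gamma^2$ by at most $2h\|a\|_{L^\infty}^2$. Hence $A$ is a continuous function of the length of the slab. At length zero we have $A\lesa\E$, by Sobolev embedding and the equation. By continuity, it suffices to prove the theorem under the extra assumption $A\le\delta$, where $\delta$ is a small constant.

Applying $P_\lambda$ to \eqref{eq:EL} shows that $z=w_\lambda$ and $R=R^{(\lambda)}$ satisfy the hypotheses of Theorem \ref{thm:energy}. Since $H^s$ is an algebra we have $\|G(w(0))\|_{H^s}\lesa\E$, and so the sequence $\|R^{(\lambda)}(0)\|_{L^2_x}$ has $\ell^2_s$ norm $O(\E)$. Moreover \eqref{eq:dt} gives
$$\|\p_tw_\lambda\|_{\Xt}\lesa\lambda\|w_\lambda\|_X+\|P_\lambda\p^\alpha G_\alpha\|_{L^2}\lesa\lambda\big(\|w_\lambda\|_X+n_\lambda\big).$$
Theorem \ref{thm:energy}(i) and Corollary \ref{cor:nonlinear} now yield $M\lesa\E+A^2M$. For small $\delta$ we conclude that $M+\|n\|_{\ell^2_s}\lesa\E$.

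To recover $A$, let $u=P_\lambda[w+\frac12G]$. By \eqref{eq:dirac} we have $\D u=JP_\lambda H$, and
\begin{equation}\label{eq:uH}
\|u(0)\|_{L^2_x}+\|u\|_{\Xt}+\lambda^{-1}\|P_\lambda H\|_Z\lesa\lambda^{-s}\E.
\end{equation}
Theorem \ref{thm:curve} gives $\|u\|_\Gamma\lesa\lambda^{1-s}\E$. Bernstein's inequality and Lemma \ref{lem:basic}(i) give $\|P_\lambda G\|_\Gamma\lesa\lambda n_\lambda$ and $\|w_\lambda\|_{L^\infty}\lesa\lambda b_\lambda$. Thus $\|w_\lambda\|_Y\lesa\lambda^{1-s}\E$, and because $s>2$,
$$\|w\|_{Y^1}\lesa\sum_\lambda\lambda^{2-s}\E\lesa\E.$$
For the time derivative we use \eqref{eq:dt} once more. We have
$$\|\p^\alpha G_\alpha\|_{L^2_tL^\infty_x}\lesa\sum_\lambda\lambda^2n_\lambda\lesa\E,\qquad \|\p^\alpha G_\alpha\|_{L^\infty}\lesa A^3.$$
Hence $A\lesa\E+A^3$, and so $A\lesa\E$. The last bound in the theorem now follows from Corollary \ref{cor:nonlinear}.
\end{proof}

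\begin{proof}[Proof of Theorem \ref{thm:general}]
The equation is invariant under $t\mapsto-t$, so we only consider $t\ge0$. For $w(0)\in H^\infty$, global existence follows from Theorem \ref{thm:apriori} and Subsection \ref{subsec:local}. On $[0,\infty)\times\RR^2$ we obtain
\begin{equation}\label{eq:global1}
\sum_\lambda\lambda^{2s}\|w_\lambda\|_{L^\infty_tL^2_x}^2\lesa\E^2,\qquad \|P_\lambda G\|_{L^2_{t,x}}+\|\p_tP_\lambda G\|_{L^2_{t,x}}\lesa\E.
\end{equation}
Let $u=P_\lambda[w+\frac12G]$ and $0\le t_0<\dots<t_l=T$. By \eqref{eq:uH}, the spinor $P_\lambda H$ satisfies \eqref{eq:Z} on $S_T$ with $\|g\|_{L^2}\lesa\E$. A free wave $v=\U(t)f$ has $\|v\|_X\le\|f\|_{L^2}$ by \eqref{eq:flux}. Testing $\D u=JP_\lambda H$ against $v$ therefore bounds the increment of $\U(-t)u(t)$ over $[t_{i-1},t_i]$ by $C\|g\|_{L^2([t_{i-1},t_i]\times\RR^2)}$. Consequently
\begin{equation}\label{eq:global2}
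\sum_{i=1}^l\big\|\U(-t_i)u(t_i)-\U(-t_{i-1})u(t_{i-1})\big\|_{L^2_x}^2\lesa\E^2.
\end{equation}

For general data we truncate in frequency. By continuous dependence and Fatou's lemma, \eqref{eq:global1} and \eqref{eq:global2} hold on every compact subinterval of the lifespan. The solution is therefore global and obeys both bounds. Uniqueness, continuous dependence and persistence of regularity come from the local theory.

It remains to prove scattering. By \eqref{eq:global2}, $\U(-t)u(t)$ converges in $L^2$ as $t\to\infty$. The second bound in \eqref{eq:global1} gives $\|P_\lambda G(t)\|_{L^2}\to0$. So $\U(-t)[w_\lambda(t)]$ converges for each $\lambda$, and the first bound in \eqref{eq:global1} shows that $\U(-t)[w(t)]$ has a limit $f_+$ in $H^s$. The spinors $[z]$ with $\operatorname{curl}z'=0$ form a closed subspace of $H^s$. On this subspace $\U(t)$ acts as the free wave evolution, because $\D[d\phi]=(\Box\phi)\id$. In particular the subspace is invariant and contains $f_+$. Hence $\U(t)f_+=[d\phi_+(t)]$ with $\Box\phi_+=0$.
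\end{proof}

\subsection{The Chaplygin gas}

We recall the correspondence of \cite{BH}. A smooth irrotational solution of \eqref{eq:euler} has a potential $\Phi$ with
$$\bv=\nabla\Phi,\qquad \varrho^{-2}=1+2\p_\tau\Phi+|\nabla\Phi|^2.$$
The system then reduces to the continuity equation, which is the Euler-Lagrange equation of $\int(1+2\p_\tau\Phi+|\nabla\Phi|^2)^{1/2}$. This integral is the Lorentzian volume of the hypersurface $(\tau,x)\mapsto(\tau+\Phi,x,\Phi)$ in $\RR^{1+3}$, and variations of $\Phi$ are transversal to it. So the equation states that the hypersurface is minimal. When the gradients are small we may write it as a graph by setting
\begin{equation}\label{eq:BH}
t=\tau+\Phi(\tau,x),\qquad \phi(t,x)=\Phi(\tau,x),\qquad\text{so that}\qquad d\phi=\frac{(\p_\tau\Phi,\nabla\Phi)}{1+\p_\tau\Phi}.
\end{equation}
Thus $\Phi$ gives a solution of \eqref{eq:euler} if and only if $\phi$ solves \eqref{eq:membrane} with $q=1$. The inverse change of variables is $\tau=t-\phi(t,x)$.

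In the plane, smallness of $\bv_0$ in $H^s$ gives no bound on the oscillation of its potential. The surfaces $\{\tau=0\}$ and $\{t=0\}$ may therefore be far apart, and the local theory cannot compare the data on them. The next lemma does this. We write $U=(\varrho-1,\bv)$.

\begin{lemma}\label{lem:gas}
Let $2<s\le3$. There is $\epsilon_1>0$ with the following property. Let $\phi$ be the global solution of \eqref{eq:membrane} with $q=1$ and data in $C_0^\infty$, and assume $\E=\|d\phi(0)\|_{H^s}<\epsilon_1$. Then \eqref{eq:BH} defines a global smooth solution of \eqref{eq:euler}, and
$$\|U\|_{W^{1,\infty}(\RR^{1+2})}\lesa\E\lesa\E_0,\qquad\text{where }\E_0=\big\|U|_{\tau=0}\big\|_{H^s}.$$
\end{lemma}

\begin{proof}
By Theorem \ref{thm:apriori}, $w=d\phi$ and its first derivatives are $O(\E)$. Hence $(t,x)\mapsto(\tau,x)$ is a bi-Lipschitz diffeomorphism of $\RR^{1+2}$, and the first inequality holds. Let $\Omega_i=\{(t,x):|\tau|<i\}$, and let $\chi=\chi(\tau)$ be a smooth cutoff which equals $1$ on $\Omega_2$ and is supported in $\Omega_3$. We claim that
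\begin{equation}\label{eq:layer}
\|\chi w\|_{H^s(\RR^{1+2})}\lesa\E_0.
\end{equation}

By \eqref{eq:classical} and \eqref{eq:euler} we have $\|U(\tau)\|_{H^s}+\|\p_\tau U(\tau)\|_{H^{s-1}}\lesa\E_0$ for $|\tau|\le4$. Express the $(t,x)$ derivatives of $\chi w$ of order at most two in the coordinates $(\tau,x)$, and use \eqref{eq:euler} to eliminate $\p_\tau U$. The result is a sum of the terms $\nabla^2U$, $\nabla U\otimes\nabla U$, $\nabla U$ and $U$, with uniformly Lipschitz coefficients supported in $|\tau|\le3$. The last three terms are $O(\E_0)$ in $H^1_{\tau,x}$. The first is $O(\E_0)$ in $L^2_\tau H^{s-2}_x\cap H^1_\tau H^{s-3}_x$, which embeds in $H^{s-2}_{\tau,x}$. As $0<s-2\le1$, this space is preserved by Lipschitz multipliers and by bi-Lipschitz changes of variables. This proves \eqref{eq:layer}.

Since $\phi_0$ is bounded and $|\p_t\phi|\le\frac12$, the set $\Omega_3$ lies in a slab $\{|t|<t_*\}$. Applying Theorem \ref{thm:main} in both time directions gives $\|w(-t_*)\|_{H^s}\approx\E$. So Theorem \ref{thm:apriori} holds on this slab, and in particular $\|w\|_X\lesa\E$. Let
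$$W=\min\big\{1,\max\{0,\tfrac12(\tau+1)\}\big\}.$$
This is a slow time function, and $|u|_W\approx|u|$ on $\Omega_1$. Hence $\|w^y\|_{L^2(\Omega_1)}\lesa\|w\|_X\lesa\E$ for all $y$. If $(t,x)\in\Omega_1$ and $(t,x-y)\notin\Omega_2$, then $|y|\gtrsim\E^{-1}$ because $|\nabla\phi|\lesa\E$. Therefore
$$\big\|P_\lambda\big((1-\chi)w\big)\big\|_{L^2(\Omega_1)}\lesa\E\int_{|y|\gtrsim\E^{-1}}|\psi_\lambda(y)|\,dy\lesa\lambda^{-4}\E^2.$$
Now apply Theorem \ref{thm:energy}(ii) to each $w_\lambda$ and sum. With Theorem \ref{thm:apriori} and \eqref{eq:layer} we get
$$\E^2\lesa\sum_\lambda\lambda^{2s}\|w_\lambda\|_{L^2(\Omega_1)}^2+\E^4\lesa\E_0^2+\E^4,$$
and the last term is absorbed for small $\epsilon_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gas}]
By the continuation criterion we may assume $s\le3$. Gradients of test functions are dense among the curl free fields in $H^s$. So by Subsection \ref{subsec:local} it suffices to treat $\varrho_0-1\in C_0^\infty$ and $\bv_0=\nabla\Phi_0$ with $\Phi_0\in C_0^\infty$, provided the constants do not depend on the data.

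For $\theta\in[0,1]$ let $\Phi^\theta$ be the potential of the maximal solution with initial density $1+\theta(\varrho_0-1)$ and initial potential $\theta\Phi_0$. Let $\tau_*=2\|\Phi_0\|_{L^\infty}+1$, and fix a small constant $\delta_1\le\frac14$. Call $\theta$ \emph{good} if the following two conditions hold.
\begin{enumerate}
\item[(a)] $\Phi^\theta$ exists for $|\tau|\le\tau_*$, and $\sup|(\p_\tau\Phi^\theta,\nabla\Phi^\theta)|<\delta_1$ there.
\item[(b)] The data which \eqref{eq:BH} induces on $\{t=0\}$ satisfies $\|d\phi(0)\|_{H^s}<\epsilon_1$.
\end{enumerate}
Under (a), the set $\{t=0\}$ is a smooth spacelike graph inside $\{|\tau|<\tau_*\}$ and the induced data lies in $C_0^\infty$, so (b) makes sense. The value $\theta=0$ is good. The good set is open, by finite speed of propagation and continuous dependence in every Sobolev space.

Let $\theta$ be good. The solution given by Lemma \ref{lem:gas} has the same Cauchy data as $\Phi^\theta$ on $\{t=0\}$, so the two agree for $|\tau|\le\tau_*$. Hence $\Phi^\theta$ is global, and
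\begin{equation}\label{eq:good}
\|U\|_{W^{1,\infty}(\RR^{1+2})}+\|d\phi(0)\|_{H^s}\le C\|(\varrho_0-1,\bv_0)\|_{H^s}\le C\epsilon.
\end{equation}
By continuous dependence and the continuation criterion, global existence and \eqref{eq:good} persist at any limit of good parameters. For small $\epsilon$, \eqref{eq:good} implies (a) and (b), so the good set is also closed. Thus $\theta=1$ is good, and \eqref{eq:good} is the required bound.
\end{proof}

%----------------------------------------------------------------
\section{Bounds Along Causal Curves}\label{sec:curves}
%----------------------------------------------------------------

Fix a radial $k\in C_0^\infty(\{|x|<\frac14\})$ with $k\ge0$ and $\int k=1$, and let $k_\lambda(x)=\lambda^2k(\lambda x)$.

\subsection{The inhomogeneous estimate}

We first extend Lemma \ref{lem:free} to sources in the dual of $X$.

\begin{proposition}\label{prop:inhom}
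If $u\in H^1(S_T)$, then
$$\|k_\lambda*u\|_\Gamma\lesa\lambda^{1/2}\Big(\|u(0)\|_{L^2_x}+\sup_{\|v\|_X\le1}\|\langle v,\D u\rangle\|_{L^1(S_T)}\Big).$$
\end{proposition}

\begin{proof}
Fix a causal curve $\gamma$ and a spinor valued function $h\in L^2([0,T])$, and write $B=B_\gamma$. Define
$$S(t,x)=k_\lambda(x-\gamma(t))B(t)h(t),\qquad v(t)=\int_t^T\U(t-t')S(t')\,dt'.$$
Then $v\in H^1(S_T)$, $\D v=-S$ and $v(T)=0$. Hence
$$\int_0^T\big\langle h(t),B(t)(k_\lambda*u)(t,\gamma(t))\big\rangle\,dt=\int_{\RR^2}\langle v(0),u(0)\rangle+\int_{S_T}\langle v,\D u\rangle.$$
By duality and Lemma \ref{lem:basic}(i), it is enough to show that $\|v\|_X^2\lesa\lambda\|h\|_{L^2}^2$. From \eqref{eq:flux} we have
\begin{equation}\label{eq:vX}
\|v\|_X^2\le2\int_{\RR^2}k_\lambda(y)\int_0^T|h(t)|\,\big|B(t)v(t,\gamma(t)+y)\big|\,dt\,dy.
\end{equation}

By \eqref{eq:plane},
$$\big(\U(t)(k_\lambda\id)\big)(x)=\int_{\sph^1}\Pi_\omega f_\lambda(t-\omega\cdot x)\,d\omega,\qquad f_\lambda(p)=\lambda^2f(\lambda p),$$
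where the scalar function $f$ is a multiple of the Fourier transform of $r\mapsto|r|\widehat k(r\omega)$. This function is integrable and its second derivative is a finite measure. Thus $|f(p)|\lesa(1+|p|)^{-2}$, and $\|f_\lambda\|_{L^1}\lesa\lambda$. We insert this formula into the definition of $v$ and apply \eqref{eq:BPi} on both sides of $\Pi_\omega=\Pi_\omega^2$. The $t$ integral in \eqref{eq:vX} is then at most
$$\int_{\sph^1}\int_0^T\!\!\int_0^T|h(t)|\,|h(t')|\,\dot p_\omega(t)^{\frac12}\,\dot p_\omega(t')^{\frac12}\,\big|f_\lambda\big(p_\omega(t)-p_\omega(t')-\omega\cdot y\big)\big|\,dt'\,dt\,d\omega.$$
The product of the first four factors is at most $\frac12|h(t)|^2\dot p_\omega(t')+\frac12|h(t')|^2\dot p_\omega(t)$. Since $p_\omega$ is Lipschitz and non-decreasing, we may change variables in $t'$ for the first term and in $t$ for the second. This gives the bound $2\pi\|f_\lambda\|_{L^1}\|h\|_{L^2}^2$, uniformly in $y$.
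\end{proof}

\subsection{Proof of Theorem \ref{thm:curve}}

Proposition \ref{prop:inhom} alone would give $\lambda^{1/2}\|H\|_Z$ on the right side. We remove the factor $\lambda^{1/2}$ by applying it between closely spaced level sets of a time function.

\begin{proof}[Proof of Theorem \ref{thm:curve}]
We have $\widehat k\ge\frac12$ on $\{|\xi|\le4\}$. So $u$ is the convolution of $k_\lambda*u$ with a kernel of bounded $L^1$ norm, and it suffices to estimate $\|k_\lambda*u\|_\Gamma$.

Let $W$ and $g$ be as in \eqref{eq:Z}. Choose $\varphi\in C_0^\infty((-3,3))$ equal to $1$ on $[-2,2]$, and for $i\in\ZZ$ put
$$\varphi_i=\varphi(\lambda W-i),\qquad E_i=\{|\lambda W-i|<3\}.$$
The sets $E_i$ have bounded overlap. Given $(t,x)$, pick $i$ with $|\lambda W(t,x)-i|\le1$. As $W$ is slow we have $|\nabla W|\le1$, so $\varphi_i(t,\cdot)=1$ on the ball of radius $\lambda^{-1}$ about $x$. Thus $k_\lambda*u=k_\lambda*(\varphi_iu)$ at $(t,x)$, and consequently
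\begin{equation}\label{eq:slices}
\|k_\lambda*u\|_\Gamma^2\le\sum_i\|k_\lambda*(\varphi_iu)\|_\Gamma^2.
\end{equation}

We have $\D(\varphi_iu)=\varphi_iJH+\lambda\varphi'(\lambda W-i)(\D W)u$. Note that $\langle v,JH\rangle=\tr(v\wedge H)$. So \eqref{eq:Z} and the Cauchy-Schwarz inequality for the non-negative matrix $\D W$ give
$$|\langle v,\D(\varphi_iu)\rangle|\lesa|v|_W\big(g+\lambda|u|_W\big)\quad\text{on }E_i,$$
and the left side vanishes outside $E_i$. The function
$$W_i=\tfrac16\min\big\{6,\max\{0,\lambda W-i+3\}\big\}$$
is again a time function, and $|v|_{W_i}^2=\frac\lambda6|v|_W^2$ on $E_i$. Therefore $\||v|_W\|_{L^2(E_i)}\lesa\lambda^{-1/2}\|v\|_X$. Proposition \ref{prop:inhom} now gives
$$\|k_\lambda*(\varphi_iu)\|_\Gamma\lesa\lambda^{1/2}\|(\varphi_iu)(0)\|_{L^2_x}+\big\|g+\lambda|u|_W\big\|_{L^2(E_i)}.$$
We insert this into \eqref{eq:slices}, use the bounded overlap and the last bound in Lemma \ref{lem:basic}(i), and take the infimum over $g$.
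\end{proof}

%----------------------------------------------------------------
\section{The Energy Inequality}\label{sec:energy}
%----------------------------------------------------------------

We use the canonical energy current of the linearised Lagrangian, as in Christodoulou \cite{Christodoulou}. A multiple of $|R|^2$ is added to the density so that the current is causal for the flat metric.

\begin{proof}[Proof of Theorem \ref{thm:energy}]
The form $L''(w)[\zeta,\tilde\zeta]=Q(\zeta+G'(w)\zeta,\tilde\zeta)$ is symmetric. Let
$$\Lambda(t,x,\zeta)=\tfrac12L''(w)[\zeta,\zeta]+Q(R,\zeta),\qquad \mathcal J^\alpha=z_0\cdot\frac{\p\Lambda}{\p\zeta_\alpha}-\delta^\alpha_0\big(\Lambda-2|R|^2\big),$$
where $\Lambda$ and its derivatives are evaluated at $\zeta=z$. The hypotheses state that $\p_\alpha(\p\Lambda/\p\zeta_\alpha)=0$ and $\p_\alpha z_0=\p_tz_\alpha$. So only the explicit time dependence of $\Lambda$ survives in the divergence, and
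$$\p_\alpha\mathcal J^\alpha=-\tfrac12Q\big(\p_t(G'(w))z,z\big)-Q(\p_tR,z)+2\p_t|R|^2.$$
By \eqref{eq:Qwedge} and the definition of $N$,
\begin{equation}\label{eq:div}
\|\p_\alpha\mathcal J^\alpha\|_{L^1(S_T)}\lesa r\big(r+\|z\|_X\big).
\end{equation}

Next let $\ell=(1,\omega)$ with $\omega\in\sph^1$, and write $z=z_0\otimes\ell+\bar z$, so that $\bar z$ has no time component. Then
\begin{align*}
\mathcal J^\alpha\ell_\alpha&=L''(w)[z,z_0\otimes\ell]-\tfrac12L''(w)[z,z]-Q(R,\bar z)+2|R|^2\\
&=\tfrac12L''(w)[z_0\otimes\ell,z_0\otimes\ell]-\tfrac12L''(w)[\bar z,\bar z]-Q(R,\bar z)+2|R|^2.
\end{align*}
The first term in the last line is non-negative by \eqref{eq:causal}. As $w$ is small and $Q(\bar z,\bar z)=-|\bar z|^2$, the second is at least $\frac14|\bar z|^2$. Hence $\mathcal J^\alpha\ell_\alpha\ge\frac18|\bar z|^2$. On the other hand, a direct computation gives $\langle[z],(\id+\sigma\cdot\omega)[z]\rangle=2|\bar z|^2$. At almost every point, the differential of a time function is a non-negative combination of covectors $\ell$ of the above form. Therefore
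\begin{equation}\label{eq:positive}
\mathcal J^\alpha\p_\alpha W\ge\tfrac1{16}\big|[z]\big|_W^2.
\end{equation}
Averaging over $\pm\omega$ also gives $\mathcal J^0\ge\frac18|z|^2$, while $|\mathcal J|\lesa|z|^2+|R|^2$ by definition.

Finally, for any time function $W$, an integration by parts gives
$$\int_{S_T}\mathcal J^\alpha\p_\alpha W+\int_{\{t=T\}}(1-W)\mathcal J^0=\int_{\{t=0\}}(1-W)\mathcal J^0+\int_{S_T}(1-W)\p_\alpha\mathcal J^\alpha.$$

\textbf{(i):} We drop the non-negative integral at $t=T$, use \eqref{eq:div} and \eqref{eq:positive}, and take the supremum over $W$. This yields
$$\|z\|_X^2\lesa\|z(0)\|_{L^2_x}^2+\|R(0)\|_{L^2_x}^2+r\big(r+\|z\|_X\big),$$
and (i) follows because $\|z\|_X$ is finite.

\textbf{(ii):} Now the integral at $t=T$ vanishes, and the integral at $t=0$ is at least $\frac18\|z(0)\|_{L^2_x}^2$. Since $|\nabla W|\le\p_tW\le1$, we have $|\mathcal J^\alpha\p_\alpha W|\lesa|z|^2\p_tW+|R|^2$. The claim follows from $\|R\|_{L^2}\le r$ and \eqref{eq:div}.
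\end{proof}

\end{document}
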